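\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Mor{\operatorname{Mor}}
\def\Fill{\operatorname{Fill}}
\def\sign{\operatorname{sign}}
\def\rad{\operatorname{rad}}
\def\wt{\operatorname{wt}}

\begin{document}

\title{Quantitative surgery and Gromov's linear handle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 57R65, 57R75, 11E39}

\begin{abstract}
We solve the handle form of Gromov's linear null-cobordism problem in every dimension $n\geq5$, for both oriented and unoriented cobordism.
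A null-cobordant $n$-manifold with $h$ handles bounds a manifold with at most $h/2+C(n)$ handles, and the coefficient $1/2$ is optimal.
For bordism over a finite group, we show that the Atiyah--Patodi--Singer $\rho$-invariants are the only obstruction to such a bound.
We also determine the least number of handles of an oriented null-cobordism, up to a factor of three and an additive constant, from the homology and the fundamental group of the boundary.
The proofs combine a count of surgeries below the middle dimension with a local-to-global criterion for splitting a hyperbolic plane off a singular quadratic form.
\end{abstract}
\maketitle

\section{Introduction and main results}

Thom's theorem decides whether a closed manifold $M$ is a boundary, but says little about the size of a manifold that it bounds.
Gromov~\cite[\S$5\frac57$]{Gro96} raised this question for two measures of size, and expected a linear answer for each.

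The first measure is the least volume $V(M)$ of a metric of bounded local geometry; see also~\cite{Gro99}.
Its PL counterpart is the least number $\Delta(M)$ of top-dimensional simplices in a triangulation.
Chambers, Dotterrer, Manin, and Weinberger~\cite{CDMW} found null-cobordisms of volume $O(V(M)^{1+\epsilon})$, and Manin and Weinberger~\cite{MW} proved the corresponding PL result under bounded local geometry.
Linear bounds are known for bordisms to a trivial end over suitable groups, by work of Cha and Lim~\cite{CL}, Lim and Weinberger~\cite{LW}, and Lim~\cite{Lim}.
These bordisms have a second boundary component, and do not give null-cobordisms.

The second measure is the \emph{Morse complexity} $\Mor(X)$, the least number of handles in a handle decomposition of a compact manifold $X$.
For a null-cobordant $M$, put
\[
\Fill(M):=\min\{\Mor(W)\mid \partial W=M\},
\]
where $W$ is required to be oriented in the oriented setting.
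Gromov's handle problem~\cite[\S$5\frac57$.I]{Gro96} is to bound $\Fill(M)$ linearly in terms of $\Mor(M)$.
Infinitely many manifolds can have the same Morse complexity, so it is not evident that there is any bound at all.
Our main result is the following.

\begin{theoremA}\label{thm:A}
For every $n\geq5$ there is a constant $C(n)$ such that every null-cobordant closed smooth $n$-manifold $M$ satisfies
\[
\Fill(M)\leq\tfrac12\Mor(M)+C(n).
\]
This holds in both the oriented and the unoriented setting.
If $M$ is simply connected, then also $\Fill(M)\geq\frac12\Mor(M)$.
\end{theoremA}

Thus the optimal coefficient is $1/2$ in every dimension $n\geq5$.
A manifold of bounded local geometry has a triangulation with $O(\operatorname{vol}M)$ simplices~\cite{BDG}, and a triangulation gives one handle for each simplex.
Hence $M$ bounds a manifold with at most $C'(n)\cdot V(M)$ handles.
We do not prove the linear conjecture for the \emph{volume} of $W$: our method counts handles, and does not control their attaching maps.

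Theorem~\ref{thm:A} is a special case of a result on bordism over a finite group $G$.
If $M$ is equipped with a map to $BG$, let $\Fill_G(M)$ be the same minimum, taken over those $W$ to which the map extends.
Suppose that $M$ is oriented, has odd dimension, and bounds $W$ over $G$.
For an irreducible unitary representation $\alpha$ of $G$, the signature defect
\[
\rho_\alpha(M):=\sign_\alpha(W)-\dim\alpha\cdot\sign(W)
\]
is independent of $W$, and is, up to sign, the Atiyah--Patodi--Singer $\rho$-invariant~\cite{APS}.
Here $\sign_\alpha$ is the signature with coefficients in $\alpha$, and $\sign(W)=0$ when $4\nmid\dim W$.
Put $|\rho(M)|:=\max_\alpha|\rho_\alpha(M)|$.
In even dimensions, and in the unoriented setting, put $|\rho(M)|:=0$.

\begin{theoremA}\label{thm:B}
Let $n\geq5$ and let $G$ be a finite group.
There is a constant $C(n,G)$ such that every closed smooth $n$-manifold $M$ that is null-bordant over $G$ satisfies
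\[
\frac{|\rho(M)|}{2|G|}\;\leq\;\Fill_G(M)\;\leq\;\tfrac12\Mor(M)+2|G|\cdot|\rho(M)|+C(n,G).
\]
This holds in both the oriented and the unoriented setting.
\end{theoremA}

The left inequality is the familiar principle that an efficient bordism bounds a signature defect.
Its $L^2$ form underlies the estimates for Cheeger--Gromov invariants in~\cite{Cha,CL,LW,Lim}.
The right inequality is a converse: over a finite group, a large signature defect is the only thing that can prevent a null-bordism with $O(\Mor(M))$ handles.

Finally, we determine the order of magnitude of $\Fill(M)$ itself.
Let $b_i$ be the rank of $H_i(M;\Z)$, let $t_i$ be the least number of generators of its torsion subgroup, and put $\beta(M):=\sum_i(b_i+2t_i)$.
Let $\wt(M)$ be the least number of elements that normally generate $\pi_1(M)$.

\begin{theoremA}\label{thm:C}
Let $M$ be a connected closed oriented smooth $n$-manifold, $n\geq5$, which is an oriented boundary.
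Then
\[
\max\bigl\{\tfrac12\beta(M),\,\wt(M)\bigr\}\;\leq\;\Fill(M)\;\leq\;\tfrac12\beta(M)+2\wt(M)+C(n).
\]
\end{theoremA}

\subsubsection*{Comparison with earlier results}
Gromov sketched an argument for a linear bound when the characteristic classes of $M$ are trivial.
Manin and Weinberger~\cite[\S2]{MW} report that they could verify his assertion only for framed manifolds of dimension $n\not\equiv3\pmod4$.
Manin, Tshishiku, and Weinberger~\cite{MTW} return to the problem.
Their discussion leaves, in odd dimensions, an extra term that depends on the number of prime factors of the order of the torsion subgroup of $H_{(n-1)/2}(M)$.
This term is not bounded by $\Mor(M)$.
Theorem~\ref{thm:A} has no such term, and no hypothesis on the tangent bundle or on $n$ modulo $4$.

The same authors show that over a nontrivial group there need not be any bound in terms of $\Mor(M)$; see~\cite[\S2]{MW} and~\cite[Theorem~C]{MTW}.
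Theorem~\ref{thm:B} identifies the obstruction completely when the group is finite.

\subsubsection*{Method of the proof}
We work in Kreck's modified surgery theory~\cite{Kre}.
Spending one surgery on each handle in the lower half of $M$, we make the normal map of $M$ highly connected.
It remains to remove the superfluous middle-dimensional handles from an arbitrary null-bordism.
Their intersection form is singular, and its discriminant may involve arbitrarily many primes.
We treat all these primes at once.
The form splits off a hyperbolic plane as soon as its rank exceeds, by a constant, the number of generators of its cokernel plus the size of its signature.

For symmetric forms over $\Z$, this criterion is essentially due to Nikulin~\cite[Corollary~1.13.5]{Nik}.
We prove it over the group ring of any finite group.
For odd $n$ we apply it to the null-bordism.
For even $n$ we use it to cancel summands $S^m\times S^m$ in Kreck's stable diffeomorphism theorem.
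Cancellation of this kind is known~\cite{Kre,CS}, and our argument for it follows an idea of Galatius and Randal-Williams~\cite{GRW}.

\subsection*{Organization of the paper}
Section~\ref{sec:below} counts handles below the middle dimension.
Section~\ref{sec:forms} proves the criterion for hyperbolic planes.
Section~\ref{sec:fill} constructs the null-bordisms and proves Theorem~\ref{thm:B}.
Section~\ref{sec:sharp} proves Theorems~\ref{thm:A} and~\ref{thm:C}.
Section~\ref{sec:PL} discusses the PL category and the cases that remain open.

\section{Counting handles below the middle dimension}\label{sec:below}

In this section, we bound the number of surgeries needed to make a normal map highly connected, and describe the handle structure of a highly connected null-bordism.

\subsection{Conventions}
Fix $n\geq5$ and a finite group $G$.
Manifolds are compact and smooth.
Put $B=BSO\times BG$ in the oriented setting and $B=BO\times BG$ in the unoriented setting.
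A manifold $X$ over $G$ has a \emph{normal map} $X\to B$, whose first component classifies the stable normal bundle.
We treat this map as an inclusion.
Fix a CW model of $B$ with a finite number $c_i$ of cells in each dimension $i$.

The group $\pi=\pi_1(B)$ is finite, and has an orientation character $w\colon\pi\to\{\pm1\}$.
Give $\Lambda=\Z\pi$ the involution $\bar g=w(g)g^{-1}$.
Homology is taken with coefficients in $\Lambda$ unless others are shown.
The letter $C$ denotes constants that depend only on $n$ and $G$, and may change from line to line.

If a bordism from $M$ to $M'$ has $a$ handles, then turning it upside down gives
\begin{equation}\label{eq:glue}
\Fill_G(M)\leq a+\Fill_G(M').
\end{equation}

We use surgery below the middle dimension in the following form~\cite[Theorems~1.1 and~1.2]{Wall}.
If $X$ is a $q$-manifold over $G$ and $2i\leq q$, then any element of $\pi_i(B,X)$ can be killed by attaching an $i$-handle to $X\times I$ over $B$.
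Finitely many such surgeries in the interior make $X\to B$ $\lfloor q/2\rfloor$-connected.

\subsection{Surgery on the boundary}

\begin{lemma}\label{lem:below}
Let $M$ be a closed $n$-manifold over $G$, possibly empty, with a decomposition having $h_i$ handles of index $i$.
Let $k\geq2$ and $2k\leq n$.
There is a bordism $V$ over $G$ from $M$ to a manifold $M'$ such that:
\begin{enumerate}
\item $V$ has exactly $h_{i-1}+c_i$ handles of index $i$ for $0\leq i\leq k$, and no others;
\item $M'\to B$ is $k$-connected;
\item if $2k<n$, then the $\Lambda$-module $H_{k+1}(B,M')$ is generated by $h_k+c_{k+1}$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $M$ as a CW complex with $h_i$ cells of dimension $i$.
Let $Z\simeq B$ be the mapping cylinder of a cellular approximation to the normal map.
The pair $(Z,M)$ has $h_{i-1}+c_i$ cells of dimension $i$.
We realize those of dimension at most $k$ as handles, in order of dimension.

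Suppose that a bordism $V'$ from $M$ to $M''$ realizes the cells treated so far, and that the next cell has dimension $i\leq k$.
Seen from $M''$, all handles of $V'$ have index at least $n+1-k>k$.
So the attaching map of the cell can be pushed into $M''$.
The cell then defines an element of $\pi_i(B,M'')$, and we attach the corresponding handle.

At the end, $V\simeq M\cup Z^{(k)}$ over $B$.
Hence $V\to B$ is $k$-connected, and $H_{k+1}(B,V)$ is generated by $h_k+c_{k+1}$ elements.
The handles of $(V,M')$ have index at least $k+1$, which gives (2).
If $2k<n$, they have index at least $k+2$.
Then $H_{k+1}(B,M')\cong H_{k+1}(B,V)$, which gives (3).
\end{proof}

\subsection{Highly connected null-bordisms}
The ring $\Lambda$ has stable rank at most two.
Consequently, for $r\geq2$, stably free modules of rank $r$ are free and $GL_r(\Lambda)\to K_1(\Lambda)$ is surjective~\cite[Chapters~IV and~V]{Bass}.
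For a $2m$-manifold $W$, put
\[
r(W):=(-1)^m\bigl(\chi(W)-\chi(B^{(m-1)})\bigr).
\]

\begin{lemma}\label{lem:handles}
Let $W$ be a $2m$-manifold over $G$ with $m\geq3$.
Suppose that $W\to B$ is $m$-connected, $\partial W\to B$ is $(m-1)$-connected, and $r(W)\geq2$.
Then there is a handlebody $T$, homotopy equivalent over $B$ to $B^{(m-1)}$ and having $\sum_{i<m}c_i$ handles, such that $W$ is obtained from $T$ by attaching $r(W)$ handles of index $m$.
\end{lemma}

\begin{proof}
Lift $B^{(m-1)}\to B$ to $W$ up to homotopy.
By general position, its cells can be thickened one at a time to handles in the interior of $W$.
This gives $T$.
Put $Y=W\setminus\operatorname{int}T$.
The manifolds $\partial T$, $Y$, and $\partial W$ all have fundamental group $\pi$.

The pairs $(W,T)$ and $(W,\partial W)$ are $(m-1)$-connected.
By excision and general position, so are $(Y,\partial T)$ and $(Y,\partial W)$.
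Handle trading~\cite{WallGC} therefore gives a decomposition of $(Y,\partial T)$ with handles of indices $m$ and $m+1$ only.

By duality, $H^{m+1}(Y,\partial T)$ vanishes with all coefficients.
So the boundary map $\partial\colon C_{m+1}\to C_m$ of the handle chain complex is split injective.
Write $C_m=\partial C_{m+1}\oplus P$.
The module $P$ is stably free of rank $r(W)\geq2$, and is therefore free.
The boundaries of the $(m+1)$-handles, together with a basis of $P$, form a basis of $C_m$.
Choose the basis of $P$ so that the change from the handle basis of $C_m$ is trivial in $K_1(\Lambda)$.

After adding cancelling pairs of handles, this change of basis is a product of elementary matrices, and is realized by sliding $m$-handles.
Now $\partial$ sends the $(m+1)$-handles to distinct $m$-handles.
As in the proof of the $s$-cobordism theorem, the Whitney trick cancels these pairs.
Exactly $r(W)$ handles remain.
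\end{proof}

\section{Hyperbolic planes in singular quadratic forms}\label{sec:forms}

In this section, we prove the algebraic criterion on which the construction rests.
It holds for any finite group $\pi$ and any character $w$.
A subscript $p$ denotes $p$-adic completion.

\subsection{Quadratic forms}
Fix $\epsilon=\pm1$ and put $Q=\Lambda/\{a-\epsilon\bar a\}$.
A \emph{quadratic form} on a right $\Lambda$-module $F$ consists of a biadditive map $\lambda\colon F\times F\to\Lambda$ and a map $\mu\colon F\to Q$ such that
\begin{gather*}
\lambda(xa,yb)=\bar a\lambda(x,y)b,\qquad \lambda(y,x)=\epsilon\overline{\lambda(x,y)},\qquad \lambda(x,x)=\mu(x)+\epsilon\overline{\mu(x)},\\
\mu(xa)=\bar a\mu(x)a,\qquad \mu(x+y)=\mu(x)+\mu(y)+\lambda(x,y).
\end{gather*}
No nondegeneracy is assumed.
We write $\hat\lambda\colon F\to F^*$ for the adjoint $x\mapsto\lambda(x,-)$.
If $\lambda(x,x)=0$, then $2\mu(x)=0$.

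A \emph{hyperbolic pair} is a pair $x,y$ with $\lambda(x,y)=1$ and $\mu(x)=\mu(y)=0$.
If $\mu(x)=0$ and $\lambda(x,y)=1$, then $x$ belongs to a hyperbolic pair: replace $y$ by $y-\epsilon xb$, where $b\in\Lambda$ represents $\mu(y)$.
We write $H(P)$ for the hyperbolic form on $P\oplus P^*$.

Over a semisimple algebra of characteristic zero, every $\epsilon$-hermitian form $E$ has a Witt decomposition $E=\rad E\oplus H(P)\oplus E_{\mathrm{an}}$ with $E_{\mathrm{an}}$ anisotropic.
Since $H(S)\cong H(S^*)$ for each simple module $S$, counting multiplicities gives:
\begin{itemize}
\item[$(*)$] if the module $P\oplus P^*$ contains a free module of rank $2k$, then $H(P)$ contains the hyperbolic form on a free module of rank $k$.
\end{itemize}

\begin{definition}
For a form on a finitely generated free $\Lambda$-module $F$, let $d(F)$ be the least number of generators of $\operatorname{coker}\hat\lambda$.
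For a form $E$ over $\R\pi$, put $s(E):=\dim_\R E_{\mathrm{an}}$.
For a form $F$ over $\Lambda$, put $s(F):=s(F\otimes\R)$.
\end{definition}

\begin{lemma}\label{lem:summand}
\leavevmode
\begin{enumerate}
\item Let $\phi$ be a homomorphism defined on $F=\Lambda^r$ whose image is generated, as an abelian group, by $k$ elements.
Then $\ker\phi$ contains a free submodule $F_0$ such that $F/F_0$ is free of rank at most $k$.
\item If $F$ carries a form, then such an $F_0$ satisfies $d(F_0)\leq d(F)+k$.
\item If $E'\subseteq E$ is an $\R\pi$-submodule of real codimension $k$, then $s(E')\leq s(E)+2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\phi(\Z^r)$ is generated by $k$ elements.
By the Smith normal form, $\Z^r$ has a basis with at least $r-k$ members in $\ker\phi$.
This is also a $\Lambda$-basis of $\Lambda^r$.

(2) The cokernel for $F_0$ is a quotient of $F^*/\hat\lambda(F_0)$, which is generated by $d(F)+k$ elements.

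(3) Let $\iota(E)$ be the largest real dimension of a totally isotropic submodule.
Then $s(E)=\dim E+\dim\rad E-2\iota(E)$.
On passing to $E'$, the dimension drops by $k$, the radical grows by at most $k$, and $\iota$ drops by at most $k$.
\end{proof}

\subsection{Local and rational hyperbolic planes}

\begin{lemma}\label{lem:local}
Let $F$ be a quadratic form on $\Lambda^r$ with $r-d(F)>2|\pi|+2k$.
Then $F_p$ contains $H(\Lambda_p^k)$ for every prime $p$.
\end{lemma}

\begin{proof}
The orthogonal complement of a hyperbolic pair in $F_p$ is free of rank $r-2$, by the Krull--Schmidt theorem, and its adjoint has the same cokernel.
So it suffices to find one hyperbolic pair in a form on $\Lambda_p^r$ whose cokernel has $d$ generators, where $e=r-d>2|\pi|$.

Modulo the Jacobson radical, $\Lambda_p$ is semisimple, and the image of $\hat\lambda$ contains a free summand of rank $e$.
A matrix that is invertible modulo the radical is invertible.
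Hence there are $u_1,\dots,u_e,v_1,\dots,v_e\in F_p$ with $\lambda(u_i,v_j)=\delta_{ij}$.

Choose representatives $m_i\in\Lambda_p$ of $\mu(u_i)$.
For integers $a_i$ and $x=\sum u_ia_i$, the class $\mu(x)$ is represented by
\[
\sum_i a_i^2m_i+\sum_{i<j}a_ia_j\lambda(u_i,u_j).
\]
The vanishing of this element modulo $p$ is a system of $|\pi|$ homogeneous quadratic equations in $e>2|\pi|$ unknowns.
By the Chevalley--Warning theorem, it has a solution with some $a_j$ prime to $p$.
Then $y=v_ja_j^{-1}$ satisfies $\lambda(x,y)=1$.

Suppose that $\mu(x)$ is represented by $a\in p^\ell\Lambda_p$, where $\ell\geq1$.
Then $\mu(x-ya)=\bar a\mu(y)a$ is represented by an element of $p^{2\ell}\Lambda_p$, and $\lambda(x-ya,y)\equiv1\pmod{p^\ell}$.
Replace $x$ by $x-ya$, rescale $y$ to restore $\lambda(x,y)=1$, and repeat.
In the limit, $\mu(x)=0$ and $\lambda(x,y)=1$.
\end{proof}

Put $A=\Q\pi$, and write $A_v=A\otimes\Q_v$ for a place $v$ of $\Q$.
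We use the Hasse principle for isotropy, due to Hasse and Minkowski, Landherr, and Kneser~\cite[Chapter~10]{Sch}, in the following form.
\emph{Let $D$ be a finite-dimensional division algebra over $\Q$ with involution.
A nondegenerate $(\pm1)$-hermitian form of dimension at least five over $D$ is isotropic if it contains $H(D\otimes\Q_v)$ for every $v$.}

\begin{lemma}\label{lem:rational}
Let $E$ be an $\epsilon$-hermitian form over $A$.
If $E\otimes\Q_v$ contains $H(A_v^7)$ for every place $v$, then $E$ contains $H(A^2)$.
\end{lemma}

\begin{proof}
We may discard the radical, and treat separately each factor of $A$ that is simple as an algebra with involution.
If the factor consists of two simple algebras exchanged by the involution, then every nondegenerate form is hyperbolic, and $(*)$ applies.

Otherwise the factor is $M_k(D)$.
By Morita equivalence, we have a form over $D$ that contains $H((D\otimes\Q_v)^{7k})$ for every $v$, and we must show that its Witt index is at least $2k$.
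If not, then by Witt cancellation its anisotropic part contains $H((D\otimes\Q_v)^5)$ for every $v$.
This contradicts the Hasse principle.
\end{proof}

\subsection{Integral hyperbolic planes}

\begin{theorem}\label{thm:split}
Let $F$ be a quadratic form on $\Lambda^r$.
If
\[
r\geq d(F)+s(F)+10|\pi|+15,
\]
then $F$ contains a hyperbolic pair.
\end{theorem}

\begin{proof}
Write $d=d(F)$ and $s=s(F)$.
We first construct a totally isotropic rational submodule of rank two which is well placed at the bad primes.
We then find an integral vector in it, up to the radical.

\smallskip
\noindent\emph{Step 1: a rational hyperbolic subform.}
By Lemma~\ref{lem:local}, $F_p$ contains $H(\Lambda_p^7)$ for all $p$.
The quotient of $F\otimes\R$ by its radical contains a free $\R\pi$-module of rank $r-d$.
Each simple module occurs at most $s$ times in the anisotropic part.
So the hyperbolic part contains a free module of rank $r-d-s\geq14$, and hence contains $H((\R\pi)^7)$ by $(*)$.
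Lemma~\ref{lem:rational} now gives $e_1,e_2,f_1,f_2\in F\otimes\Q$ with
\[
\lambda(e_i,e_j)=\lambda(f_i,f_j)=0,\qquad\lambda(e_i,f_j)=\delta_{ij}.
\]

\smallskip
\noindent\emph{Step 2: approximation at the bad primes.}
Let $S$ be the finite set of primes that divide $2|\pi|$ or the order of the torsion subgroup of $\operatorname{coker}\hat\lambda$.
Pairing with the four vectors above defines a homomorphism $F\to A^4$, whose image is a free abelian group of rank at most $4|\pi|$.
By Lemma~\ref{lem:summand}, there is a free submodule $F'\subseteq F$ orthogonal to these vectors such that
\[
\operatorname{rank}F'-d(F')\geq r-d-8|\pi|>2|\pi|+4.
\]
For each $p\in S$, Lemma~\ref{lem:local} gives two mutually orthogonal hyperbolic pairs $(x_1^p,y_1^p)$ and $(x_2^p,y_2^p)$ in $F'_p$.

Given $x_1',x_2'\in F'$ and a positive integer $t$, put $D_{ij}=\lambda(x_i',x_j')$ and
\[
x_j=x_j'+te_j-\frac1{2t}\sum_{i=1}^2f_iD_{ij}\in F\otimes\Q.
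\]
Then
\[
\lambda(x_i,x_j)=D_{ij}-\tfrac12D_{ij}-\tfrac12\epsilon\overline{D_{ji}}=0.
\]
First choose $t$ divisible by a high power of every $p\in S$.
Then use the Chinese remainder theorem to choose $x_j'$ so close to $x_j^p$, for every $p\in S$, that $D_{ij}/2t$ is also $p$-adically small.
In this way $x_j$ can be made arbitrarily close to $x_j^p$.
We may therefore assume, for every $p\in S$, that:
\begin{itemize}
\item[(a)] $x_1,x_2\in F_p$, and the matrix $(\lambda(x_i,y_j^p))$ is invertible over $\Lambda_p$;
\item[(b)] $\mu(x_1)=\mu(x_2)=0$ in $Q_p$.
\end{itemize}
For (b), note that $\mu(x_j)$ is close to zero and lies in the finite torsion subgroup of $Q_p$, since $\lambda(x_j,x_j)=0$.

\smallskip
\noindent\emph{Step 3: an integral vector.}
Put $U=x_1A+x_2A$ and
\[
L=F\cap\bigl(U+\rad(F\otimes\Q)\bigr).
\]
The form $\lambda$ vanishes on $L$.
So $\mu$ is additive on $L$, and $L_0=\{x\in L\mid\mu(x)=0\}$ is a submodule containing $2L$.
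Put $I=\hat\lambda(L_0)\subseteq F^*$.
By (a), $I\otimes\Q=\hat\lambda(U)\cong A^2$.

We claim that $F_p^*/I_p$ is projective for every prime $p$.
If $p\in S$, then $x_1,x_2\in(L_0)_p$ by (a) and (b).
By (a), their images generate a free direct summand of $F_p^*$.
This summand lies in $I_p$ and has the same rational span, so it equals $I_p$.

If $p\notin S$, then $(L_0)_p=L_p$, and $\operatorname{coker}\hat\lambda$ has no $p$-torsion.
Hence
\[
I_p=\hat\lambda(F_p)\cap\hat\lambda(U\otimes\Q_p)=F_p^*\cap\hat\lambda(U\otimes\Q_p),
\]
and $F_p^*/I_p$ is torsion-free.
Since $p\nmid|\pi|$, it is projective.
This proves the claim.

It follows that $F^*/I$ is projective.
Thus $I$ is a direct summand of $F^*$, and is projective of rank two.
By Swan's theorem~\cite{Swan}, a finitely generated projective $\Z\pi$-module is the direct sum of a free module and an ideal.
So $I$ has a summand isomorphic to $\Lambda$.
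Choose $x\in L_0$ such that $\hat\lambda(x)$ generates it.
Then $\mu(x)=0$, and $\lambda(x,y)=1$ for some $y\in F$.
Therefore $x$ belongs to a hyperbolic pair.
\end{proof}

\section{Efficient null-bordisms}\label{sec:fill}

In this section, we apply Theorem~\ref{thm:split} to manifolds of dimension $2m\geq6$, with $\epsilon=(-1)^m$, and prove Theorem~\ref{thm:B}.
Put $\Sigma=S^m\times S^m$, and let $\Sigma_0$ be the complement of a standard open disk in $\Sigma$.

We use the following facts from~\cite[Theorems~1.1 and~5.2]{Wall}.
Let $N$ be a connected $2m$-manifold over $G$ whose normal map is an isomorphism on $\pi_1$.
Based regular homotopy classes of immersed $m$-spheres with trivial normal bundle form a $\Lambda$-module $\mathcal I(N)$.
This module carries a quadratic form $(\lambda,\mu)$, where $\lambda$ is the intersection pairing.
Every element of $\pi_m(N)$ that dies in $\pi_m(B)$ is represented in $\mathcal I(N)$.

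By the Whitney trick, a hyperbolic pair in $\mathcal I(N)$ is represented by two embedded spheres that meet transversely in one point.
They can be made disjoint from any finite transverse family of embedded $m$-spheres with which their intersection numbers in $\Lambda$ vanish.
Their plumbing is an embedded copy of $\Sigma_0$.
Replacing it by a disk gives a manifold $N'$ over $G$ with $N\cong N'\#\Sigma$.

\subsection{Odd dimensions}

\begin{lemma}\label{lem:signature}
Let $W$ be a $2m$-manifold over $G$.
In the unoriented setting, $s(H_m(W))=0$.
In the oriented setting,
\[
s(H_m(W))\leq2|G|\bigl(1+\max_\alpha|\sign_\alpha(W)|\bigr).
\]
\end{lemma}

\begin{proof}
In the unoriented setting, $\pi=\langle\tau\rangle\times G$, where $\tau^2=1$ and $w(\tau)=-1$.
The central idempotent $e=(1+\tau)/2$ satisfies $\bar e=1-e$.
So every form $E$ over $\R\pi$ is the sum of the totally isotropic submodules $Ee$ and $E(1-e)$, and $s(E)=0$.

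In the oriented setting, let $E$ be the anisotropic part.
It has the same twisted signatures as $W$.
For a suitable invariant inner product, the form on $E$ is given by a $G$-equivariant isometry $J$ with $J^2=\epsilon$.
If $\epsilon=1$, the two eigenspaces of $J$ have no irreducible constituent in common.
Hence $\dim E=\sum_\alpha\dim\alpha\cdot|\sign_\alpha(W)|$.

If $\epsilon=-1$, then $J$ makes $E$ a complex representation.
It contains no complexified real representation, since that would give an isotropic submodule.
So an irreducible $\alpha$ does not occur if it has real type, and occurs at most once if it has quaternionic type.
If $\alpha$ has complex type, then $\alpha$ and $\bar\alpha$ do not both occur, and the multiplicity of $\alpha$ is at most $|\sign_\alpha(W)|$.
The estimate follows from $\sum_\alpha\dim\alpha\leq|G|$.
\end{proof}

\begin{theorem}\label{thm:odd}
Let $n=2m-1\geq5$, and let $M$ be an $n$-manifold that is null-bordant over $G$ and has a decomposition with $h_i$ handles of index $i$.
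Then
\[
\Fill_G(M)\leq\sum_{i<m}h_i+2|G|\cdot|\rho(M)|+C.
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:below} with $k=m-1$.
We obtain a bordism $V$ from $M$ to $M'$ with at most $\sum_{i<m-1}h_i+C$ handles.
The map $M'\to B$ is $(m-1)$-connected, and $H_m(B,M')$ is generated by $h_{m-1}+c_m$ elements.
The pair $(V,M')$ has no handles of index $m$.
So, with any coefficients, the $m$-dimensional homology of $V$ comes from its boundary, and the intersection form of $V$ vanishes.
Novikov additivity gives $|\rho(M')|=|\rho(M)|$.

Call a null-bordism $W$ of $M'$ over $G$ \emph{admissible} if $W\to B$ is $m$-connected, $r(W)\geq2$, and, in the oriented setting, $\sign(W)=0$.
To find one, start with any null-bordism.
If it is oriented and $m$ is even, add copies of $\pm\mathbb{CP}^m$ to make the signature zero.
Then perform interior surgeries, and finally take connected sums with $\Sigma$.

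Choose an admissible $W$ for which $r=r(W)$ is least.
By Lemma~\ref{lem:handles}, $\Mor(W)\leq r+C$.
In view of~\eqref{eq:glue}, it remains to prove that
\begin{equation}\label{eq:r}
r\leq h_{m-1}+2|G|\cdot|\rho(M)|+C.
\end{equation}

Let $T$ be as in Lemma~\ref{lem:handles}.
Then $F=H_m(W,T)$ is free of rank $r$ and contains $H_m(W)$.
The triple $(B,W,T)$ gives an exact sequence
\[
H_{m+1}(B,W)\longrightarrow F\longrightarrow H_m(B,T).
\]
The last module is generated by $c_m$ elements.
By Lemma~\ref{lem:summand}(1), the image of the first map contains a free module $F_0$ such that $F/F_0$ is free of rank at most $c_m|\pi|$.
The Hurewicz theorem identifies $H_{m+1}(B,W)$ with $\pi_{m+1}(B,W)$.
So $F_0\subseteq H_m(W)$, and a basis of $F_0$ is represented by spheres that die in $B$.
Represent these spheres in $\mathcal I(W)$.
The resulting homomorphism $F_0\to\mathcal I(W)$ gives $F_0$ a quadratic form.

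We estimate $d(F_0)$.
The adjoint of this form is the composite
\[
F_0\longrightarrow H_m(W)\longrightarrow H_m(W,M')\cong H^m(W)\longrightarrow F_0^*.
\]
The cokernel of the first map embeds in $F/F_0$, so it has at most $C$ generators.
The cokernel of the second is the kernel of $H_{m-1}(M')\to H_{m-1}(W)\cong H_{m-1}(B)$.
This is a quotient of $H_m(B,M')$, so it has at most $h_{m-1}+c_m$ generators.
The last map is surjective, because $W$ has no handles of index above $m$ and $F_0$ is a direct summand of the chain module $F$.
Thus
\[
d(F_0)\leq h_{m-1}+C.
\]
In the oriented setting, $\sign_\alpha(W)=\rho_\alpha(M')$.
So Lemmas~\ref{lem:signature} and~\ref{lem:summand}(3) give, in both settings,
\[
s(F_0)\leq2|G|\cdot|\rho(M)|+C.
\]

Suppose that~\eqref{eq:r} fails for a sufficiently large $C$.
Then $r\geq4$, and $F_0$ contains a hyperbolic pair by Theorem~\ref{thm:split}.
Hence $W\cong W'\#\Sigma$, where the two spheres of $\Sigma$ die in $\pi_m(B)$.
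It follows that $W'\to B$ is still $m$-connected.
The boundary and the signature are unchanged, and $r(W')=r-2$.
So $W'$ is admissible, contrary to the choice of $W$.
\end{proof}

\subsection{Even dimensions}
Now let $n=2m\geq6$.
Diffeomorphisms are required to respect the maps to $BG$ up to homotopy and, in the oriented setting, the orientations.

We use Kreck's stable diffeomorphism theorem~\cite[Theorem~2]{Kre}.
\emph{If two closed $2m$-manifolds $M'$ and $M_0$ have $m$-connected normal maps to $B$ and are bordant over $B$, then $M'\#a\Sigma\cong M_0\#b\Sigma$ for some $a,b\geq0$, compatibly with the normal maps.}

\begin{lemma}[Cancellation]\label{lem:cancel}
There is $g_0=g_0(\pi)\geq1$ with the following property.
Let $N$ be a connected closed $2m$-manifold over $G$ whose normal map is an isomorphism on $\pi_1$, and which contains $g_0$ disjoint copies of $\Sigma_0$.
Let $A_1,A_2\subseteq N$ be any two embedded copies of $\Sigma_0$, and let $N_i$ be obtained by replacing $A_i$ by a disk.
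Then $N_1\cong N_2$.
\end{lemma}

\begin{proof}
The $g_0$ disjoint copies span a hyperbolic form $F=H(\Lambda^{g_0})$ in $\mathcal I(N)$, for which $d(F)=s(F)=0$.
Put the four core spheres of $A_1$ and $A_2$ in general position.
Intersection with them defines a homomorphism $F\to\Lambda^4$.
By Lemma~\ref{lem:summand}, its kernel contains a free module $F_0$ with
\[
\operatorname{rank}F_0\geq2g_0-4|\pi|,\qquad d(F_0)\leq4|\pi|,\qquad s(F_0)\leq8|\pi|^2.
\]
If $g_0$ is large enough, Theorem~\ref{thm:split} gives a hyperbolic pair in $F_0$.
The Whitney trick realizes it by a copy $A_3$ of $\Sigma_0$ that misses the four spheres.
After shrinking $A_1$ and $A_2$ toward their cores, $A_3$ is disjoint from both.

Let $N_3$ be obtained by replacing $A_3$ by a disk, and $N_{13}$ by replacing both $A_1$ and $A_3$.
Each of $N_1$ and $N_3$ is a connected sum $N_{13}\#\Sigma$.
Two disks in $N_{13}$ are ambient isotopic up to a reflection, and a reflection of the standard disk extends over $\Sigma$.
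Hence $N_1\cong N_3$.
Likewise $N_2\cong N_3$.
\end{proof}

\begin{theorem}\label{thm:even}
If $n=2m\geq6$ and $M$ is null-bordant over $G$, then $\Fill_G(M)\leq\frac12\Mor(M)+C$.
\end{theorem}

\begin{proof}
Fix a decomposition of $M$ with $h_i$ handles of index $i$, where $\sum h_i=\Mor(M)$.
Lemma~\ref{lem:below} with $k=m$ gives a bordism $V$ from $M$ to $M'$ with at most $\sum_{i<m}h_i+C$ handles.
Applied to the empty manifold, it gives a manifold $M_0$ with $\Fill_G(M_0)\leq C$.
Both $M'$ and $M_0$ are null-bordant over $G$ and have $m$-connected normal maps.

Put $\delta=\frac12(-1)^m(\chi(M')-\chi(M_0))$.
Since $V$ has odd dimension, $\chi(M')=2\chi(V)-\chi(M)$.
Counting the handles of $V$ gives
\[
\chi(M')=\chi(M)-2\sum_{i<m}(-1)^ih_i+2\chi(B^{(m)}),\qquad\chi(M_0)=2\chi(B^{(m)}).
\]
Therefore
\begin{equation}\label{eq:delta}
2\delta=h_m+\sum_{i>m}(-1)^{m+i}h_i-\sum_{i<m}(-1)^{m+i}h_i.
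\end{equation}
The mod $2$ Betti numbers of $M'$ agree with those of $B$ below degree $m$, and are determined by duality above degree $m$.
Hence $\delta\geq-C$.

By Kreck's theorem, $M'\#a\Sigma\cong M_0\#b\Sigma$, and Euler characteristics give $b-a=\delta$.
Whenever $a\geq1$ and $b\geq g_0$, Lemma~\ref{lem:cancel} lowers both $a$ and $b$ by one.
So we may assume that $a=0$ or $b<g_0$.
In the first case $a+b=\delta$, and in the second $a+b\leq2g_0-\delta$.
In both cases $a+b\leq\delta+C$.

A connected sum with $\Sigma$ is effected by attaching a single $m$-handle.
Thus~\eqref{eq:glue} gives $\Fill_G(M')\leq a+b+C$, and
\[
\Fill_G(M)\leq\sum_{i<m}h_i+\delta+C.
\]
The dual decomposition of $M$ gives in the same way
\[
\Fill_G(M)\leq\sum_{i>m}h_i+\delta^*+C,
\]
where $\delta^*$ is obtained from~\eqref{eq:delta} by replacing $h_i$ with $h_{2m-i}$.
Since $\delta+\delta^*=h_m$, averaging the two inequalities proves the theorem.
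\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For even $n$, the upper bound is Theorem~\ref{thm:even}.
For $n=2m-1$, apply Theorem~\ref{thm:odd} to a minimal decomposition of $M$ or to its dual.
One of the two has at most $\frac12\Mor(M)$ handles of index less than $m$.

For the lower bound, let $W$ be an oriented null-bordism over $G$.
The handle chain complex gives $|\sign_\alpha(W)|\leq\dim\alpha\cdot\Mor(W)$ and $|\sign(W)|\leq\Mor(W)$.
Hence $|\rho(M)|\leq2|G|\cdot\Mor(W)$.
\end{proof}

\section{Sharp bounds for null-cobordisms}\label{sec:sharp}

In this section, we take $G$ to be trivial and compare the upper bound with two elementary lower bounds.
Note that $\beta(M)$ is the least total rank of a free chain complex over $\Z$ with the homology of $M$.
By theorems of Smale~\cite{Sma} for $n\geq6$ and Barden~\cite{Bar} for $n=5$, a simply connected closed $n$-manifold satisfies
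\begin{equation}\label{eq:smale}
\Mor(M)=\beta(M).
\end{equation}

\begin{lemma}\label{lem:lower}
If $M=\partial W$ is connected and has dimension $n\geq5$, then $\beta(M)\leq2\Mor(W)$ and $\wt(M)\leq\Mor(W)$.
\end{lemma}

\begin{proof}
We may assume that $W$ is connected.
Take a minimal decomposition of $W$, with $k_i$ handles of index $i$.
This decomposition and its dual give free models of $C_*(W;\Z)$ and $C_*(W,M;\Z)$, each of total rank $\Mor(W)$.
Up to a shift, $C_*(M;\Z)$ is chain equivalent to the mapping cone of a map between them.
This proves the first inequality.

The dual decomposition presents $\pi_1(W)$ as a quotient of $\pi_1(M)*\Phi$, with $\Phi$ free, by $k_{n-1}$ relators.
The group $\pi_1(W)$ is generated by $k_1$ elements.
So $\pi_1(M)*\Phi$, and hence its quotient $\pi_1(M)$, is normally generated by $k_1+k_{n-1}$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
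For the trivial group, $|\rho(M)|=0$, so the upper bound follows from Theorem~\ref{thm:B}.
The lower bound follows from Lemma~\ref{lem:lower} and~\eqref{eq:smale}.
\end{proof}

In particular, the connected sums of copies of $S^2\times S^{n-2}$ show that the coefficient $1/2$ cannot be lowered.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The lower bound is Lemma~\ref{lem:lower}.
For the upper bound, perform surgery on $\wt(M)$ disjoint circles that normally generate $\pi_1(M)$.
Let $V$ be the trace and $M'$ the resulting simply connected manifold.
The complex $C_*(V;\Z)$ has a free model of rank $\beta(M)+\wt(M)$, and $C_*(V,M';\Z)$ has one of rank $\wt(M)$.
Hence $\beta(M')\leq\beta(M)+2\wt(M)$.
By~\eqref{eq:glue}, Theorem~\ref{thm:A}, and~\eqref{eq:smale},
\[
\Fill(M)\leq\wt(M)+\tfrac12\beta(M')+C(n)\leq\tfrac12\beta(M)+2\wt(M)+C(n).\qedhere
\]
\end{proof}

\begin{example}
Without simple connectivity, $\Fill(M)$ can be much smaller than $\Mor(M)$.
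The group $SL_2(\mathbb F_5)^k$ has vanishing first and second homology.
By Kervaire~\cite{Ker}, it is the fundamental group of a smooth homology $n$-sphere $M_k$ for every $n\geq5$.
All characteristic numbers of $M_k$ vanish, so $M_k$ is an oriented boundary.
The group is normally generated by one element, while its least number of generators tends to infinity with $k$.
Thus $\Mor(M_k)\to\infty$, whereas $\Fill(M_k)$ is bounded by Theorem~\ref{thm:C}.
\end{example}

\section{PL analogues and remaining cases}\label{sec:PL}

The smooth structure entered the proof of Theorem~\ref{thm:A} only through general position, handle theory, and the quoted results of Wall and Kreck.
These are also available in the PL category, with $BPL$ and $BSPL$ in place of $BO$ and $BSO$.
Both spaces have finite fundamental group and finitely generated homotopy groups, and hence have models with finite skeleta.
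So the same argument proves the upper bound of Theorem~\ref{thm:A} for PL manifolds.

A triangulated $n$-manifold with $\Delta(M)$ top-dimensional simplices has fewer than $2^{n+1}\Delta(M)$ simplices in all.
Consequently, for $n\geq5$, every null-cobordant PL $n$-manifold bounds a PL manifold $W$ with
\[
\Mor(W)\leq2^n\cdot\Delta(M)+C(n).
\]
No bound on the local geometry of the triangulation is needed.

Two problems are left open.
First, our argument uses the Whitney trick, and does not apply when $n=3$ or $4$.
In dimension three, the question is whether a manifold of Heegaard genus $g$ always bounds a smooth $4$-manifold with $O(g+1)$ handles.
Second, the hyperbolic pairs of Theorem~\ref{thm:split} are found by approximation, with no control on their coefficients or on the spheres that represent them.
Theorem~\ref{thm:A} shows that counting handles or Betti numbers cannot refute the linear conjecture for volume when $n\geq5$.
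To prove that conjecture along the present lines, one would also have to bound the size of the attaching maps.

\end{document}
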